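\documentclass[11pt]{article}

\usepackage{mathrsfs, amsfonts, amsmath, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\nod}{\mathrm{nod}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\nd}{\mathrm{nd}}

\theoremstyle{definition} \newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}

\begin{document}

\title{A Madsen--Weiss theorem for real algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Real algebraic curves are the doubles of open-closed worldsheets. We show that the moduli space of all irreducible real curves of genus $g$ satisfies homology stability as soon as nodes are allowed, and we describe its stable integral homology in terms of the fixed points of a Real Thom spectrum. The same holds for every larger open class of complete intersection singularities, and for the class of all of them the spectrum is a shift of Real bordism. The main new step is to show that the curves which lie beyond the reach of Harer stability cancel from the homology.
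\end{abstract}

\tableofcontents

\section{Introduction}

A system of open and closed strings sweeps out a surface with free boundary. Given a conformal structure, such a surface can be doubled. The result is a real algebraic curve: a complex curve $C$ with an antiholomorphic involution $\sigma$. The worldsheet is $C/\sigma$, which need not be orientable, and its windows are the ovals of $C(\R)$. If $C$ has genus $g$ then $\chi(C/\sigma)=1-g$. So the real curves of genus $g$ account for all connected worldsheets of one Euler characteristic.

For closed strings, the moduli space of worldsheets, the loop space of the cobordism category and the infinite loop space of a Thom spectrum have the same homology in a stable range, component by component. This is the combined work of \cite{Harer, Tillmann, MW, GMTW}, extended to non-orientable surfaces in \cite{Wahl}.

With free boundary the three no longer agree. Baas, Cohen and Ram\'irez \cite{BCR} and Hanbury \cite{Hanbury} stabilize both the number of handles and the number of windows. In a trivial background they obtain the homology of $\Omega^{\infty}MTSO(2)\times Q(BS^{1}_{+})$. To match this with a cobordism category, Hanbury has to modify the category, and she observes that Genauer's calculation \cite{Genauer} for the unmodified one gives a different answer. The unoriented form of Genauer's spectrum can be viewed as the fixed point spectrum of $MTSO(2)$ under complex conjugation; compare Stiennon's equivariant theorem on the cobordism category \cite{Stiennon}. It is therefore the natural candidate for the stable moduli space of real curves. But the moduli space of smooth real curves of genus $g$ has $\lfloor (3g+4)/2\rfloor$ components, so not even $H_{0}$ stabilizes.

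In this paper we show that the failure is confined to smooth curves. A real curve can acquire nodes in three ways.
\begin{enumerate}
\item[\textit{(i)}] At a \emph{solitary point} $x^{2}+y^{2}=0$, a window shrinks and reappears as a crosscap.
\item[\textit{(ii)}] At a \emph{crossing} $xy=0$, a strip is pinched and reappears with a half twist.
\item[\textit{(iii)}] At a \emph{conjugate pair} of nodes, a closed string is pinched.
\end{enumerate}
The first two have codimension one, and they join the components together. We prove that the resulting space of irreducible curves has stable homology with respect to $g$ alone, and that this homology is the one predicted by fixed points. The same is true for every larger open class of complete intersection singularities. We work without a background space, since the discrepancy described above is already present there.

The gluing along these walls is familiar in string theory \cite[\S7.4]{Witten}, and Sepp\"al\"a \cite{Seppala} proved that the space of stable real curves is connected. Its rational cohomology in genus zero is computed in \cite{EHKR}. For irreducible nodal \emph{complex} curves a stable calculation was announced by Eliashberg and Galatius, as reported by Ebert and Giansiracusa \cite{EG}, who detect classes on the Deligne--Mumford stack by Pontryagin--Thom maps. The smooth case shows that a real statement does not follow formally from a complex one. The spectra that we use go back to Kazarian and were developed by Sz\H{u}cs, Ando and Sadykov \cite{Szucs, Ando, Sadykov}. The method of adding one stratum at a time comes from \cite{RS, Szucs, Kalmar}, and the use of Harer stability to compare singular and regular fibres comes from \cite{MW}.

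\medskip
\noindent \textit{Summary of results:}
Let $\cS$ be an open class of complete intersection curve singularities, as defined in section \ref{definitions}. Examples are the class $\nod$ of nodes, the simple singularities, the planar singularities, and all isolated complete intersection singularities. Let $\sR^{\cS}_{g}$ be the homotopy type of the stack of geometrically integral projective real curves of arithmetic genus $g$ with singularities in $\cS$. No condition is placed on the real locus.

In section \ref{spectra} we attach to $\cS$ a genuine $C_{2}$-equivariant Thom spectrum $E_{\cS}$, with $\pi_{0}E_{\cS}^{C_{2}}=\Z$. The universal curve gives a Pontryagin--Thom map
\[
\alpha:\sR^{\cS}_{g}\longrightarrow \Omega^{\infty}_{g}E_{\cS}^{C_{2}}
\]
to the component indexed by $1-g$. In section \ref{nodal} we prove the following.

\begin{theorem}
\label{first}
For the class of nodes, $\alpha$ is an isomorphism on $H_{i}(-;\Z)$ when $3i\leq g-3$, and a surjection when $3i\leq g$.
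\end{theorem}

For every $g$, the space $\sR^{\nod}_{g}$ has open chambers whose worldsheets are planar, or have few handles and many windows. Stability theorems for mapping class groups give no comparison between these chambers and the target. We show that such chambers, together with their walls, make no contribution to the homology in low degrees. The same is true of all chambers of orientable worldsheets. What remains is governed by stability for non-orientable surfaces and by the h-principle for fold maps.

In section \ref{pfmain} we deduce our main theorem. Here $\rho$ is the regular representation of $C_{2}$, and $MU_{\R}$ is Landweber's Real bordism spectrum \cite{Landweber}.

\begin{theorem}
\label{main}
Let $\cS$ be an open class containing at least one singular germ.
\begin{enumerate}
\item[(i)] For each $i$, the map $\alpha$ is an isomorphism on $H_{i}(-;\Z)$ for all sufficiently large $g$.
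\item[(ii)] If all germs in $\cS$ are planar, it is an isomorphism when $3i\leq g-3$ and a surjection when $3i\leq g$.
\item[(iii)] If $\cS$ is the class of all complete intersection germs, then $E_{\cS}\simeq\Sigma^{-\rho}MU_{\R}$.
\end{enumerate}
\end{theorem}

So the class of smooth curves is the only exception. We do not give an explicit range in case (iii). The stable homology can be calculated, and in section \ref{calculations} we obtain real analogues of the Mumford conjecture. Let $p(n)$ be the number of partitions of $n$.

\begin{corollary}
\label{cor}
\begin{enumerate}
\item[(a)] In the stable range $H^{*}(\sR^{\cS}_{g};\Q)$ is a free graded-commutative algebra, with the following numbers of generators.
\[
\begin{array}{l|ccc}
 & \text{nodal} & \text{planar} & \text{all} \\ \hline
\text{degree } 4i,\ i\geq1 & i+1 & i^{2}+i+1 & p(2i+1)\\
\text{degree } 4i+1,\ i\geq0 & 1 & 0 & 0
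\end{array}
\]
\item[(b)] For the class of all complete intersections, the stable mod $2$ Poincar\'e series is $\prod_{j\geq1}(1-t^{j})^{-p(j+1)}$.
\item[(c)] If $3i\leq g-3$, then $H_{i}(\Omega^{\infty}_{g}E_{\nod}^{C_{2}};\Z)$ is a direct summand of $H_{i}(\overline{\mathcal{M}}_{g}(\R);\Z)$, where $\overline{\mathcal{M}}_{g}(\R)$ is the stack of all stable real curves.
\end{enumerate}
\end{corollary}

\section{Definition and properties of the moduli spaces}

\subsection{Definitions}
\label{definitions}

A \emph{germ} is a reduced complex curve germ that is a complete intersection. We write $\delta$ for its delta invariant and $\tau$ for its Tjurina number. It has at most $\delta+1$ branches.

Fix $m$, and let $J_{n}$ be the space of polynomial maps $(\C^{n+1},0)\to(\C^{n},0)$ of degree at most $m$. Let $\cK_{n}$ be the algebraic group of $m$-jets of contact transformations $f\mapsto M\cdot(f\circ\phi^{-1})$. Taking linear parts maps $\cK_{n}$ onto $GL_{n+1}\times GL_{n}$ with unipotent kernel. We use finite determinacy \cite{Wall} in the following form. If $\tau(f)\leq m-3$, then every map germ with the same $(m-1)$-jet as $f$ is obtained from $f$ by a contact transformation with trivial linear part.

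\begin{definition}
Let $\cS$ be a set of isomorphism classes of germs which contains the smooth germ and is stable under conjugation. Let $\cS_{\leq t}$ be the subset where $\tau\leq t$. We call $\cS$ an \emph{open class} if, for all $n$, $t$ and $m\geq t+3$, the set of $f\in J_{n}$ whose zero scheme has germ in $\cS_{\leq t}$ is Zariski open. It is \emph{bounded} if $\cS=\cS_{\leq t}$ for some $t$.
\end{definition}

We write $\sm$ for the class consisting of the smooth germ. Every singular germ deforms to a node, so every other open class contains $\nod$. For a bounded class we always take $m\geq t+3$.

Let $\sR^{\cS}_{g,a,b}$ be defined like $\sR^{\cS}_{g}$, for curves with $a$ real marked points and $b$ ordered conjugate pairs of marked points. The marked points are smooth and distinct, and they carry non-zero tangent vectors compatible with $\sigma$. If $g\leq1$ and $a=b=0$, our results say only that this space is non-empty, so we set that case aside.

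A power of the dualizing sheaf, or of the divisor of marked points, embeds the curves in projective space. So the moduli stack is a quotient $[H/GL_{N}]$ of a smooth quasi-projective real variety. Let $\mathbf{Y}=(H\times\mathrm{St})/GL_{N}$, where $\mathrm{St}$ is the variety of $N$-frames in a vector space of large dimension. The manifold $Y=\mathbf{Y}(\R)$ approximates $\sR^{\cS}_{g,a,b}$ through any given degree, and we use it as a model without further comment.

Let $\pi:\mathbf{C}\to\mathbf{Y}$ be the universal curve. Coherent $H^{2}$ vanishes on a curve, so $\pi$ is simultaneously versal at all singular points of a fibre. Hence $\mathbf{C}$ is smooth and $\pi$ is a locally stable map. By \cite{Mather} it is multi-transverse to all contact orbits.

\subsection{Strata}
\label{strata}

\begin{definition}
A \emph{stratum} is a smooth, locally closed, pure-dimensional subvariety $Z\subset J_{e-1}$, with $e\geq2$, which is invariant under $\cK_{e-1}$ and conjugation and satisfies the following conditions. Its elements have zero linear part and $\tau\leq m-3$, they all have the same $\delta$, and for each $f\in Z$ the map
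\begin{equation}
\label{inj}
\C^{e}\longrightarrow(\C^{e-1}\oplus J_{e-1})/T_{f}Z,\qquad \xi\longmapsto\partial_{\xi}f,
\end{equation}
is injective. Here $\C^{e-1}$ is the space of constant maps.
\end{definition}

The cokernels of (\ref{inj}) form an equivariant vector bundle $\nu$ on $Z$, of rank $c=\operatorname{codim}Z-1\geq1$. Its fibre $\nu_{f}$ is the space of first order deformations of the germ, modulo those tangent to $Z$. The nodes form a stratum with $c=\delta=1$.

\begin{lemma}
\label{filter}
Let $\cS'\subset\cS$ be bounded open classes. One can pass from $\cS'$ to $\cS$ through finitely many open classes, adding the germs of one stratum at each step.
\end{lemma}

\begin{proof}
Let $e$ be the least embedding dimension in $\cS\setminus\cS'$. The elements of $J_{e-1}$ that define germs in $\cS\setminus\cS'$ form a locally closed invariant set, and they have zero linear part. The function $\delta$ is constructible. So this set has a non-empty invariant open subset $Z$ which is smooth and pure-dimensional and on which $\delta$ is constant.

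Suppose that (\ref{inj}) fails to be injective on an open subset of $Z$. Choose a local holomorphic non-zero section $\xi(f)$ of its kernel. Then $f\mapsto\partial_{\xi(f)}f$ is a vector field on $Z$, whose integral curves have the form $f(z+\gamma(s))$ with $\gamma'\neq0$. Thus $f^{-1}(0)$ is singular along $\gamma$, which is impossible. After shrinking $Z$ we therefore have a stratum.

Consider the open subset of $J_{n}$ where the embedding dimension is at most $e$. Elimination of variables defines, Zariski locally on this subset, a smooth morphism to $J_{e-1}$ that preserves the germs with $\tau\leq m-3$. So adding $Z$ to $\cS'$ gives an open class. The process stops by Noetherian induction, since embedding dimension is bounded on $\cS$.
\end{proof}

Suppose $\cS=\cS'\cup Z$ is one such step, and let $\mathbf{Z}\subset\mathbf{C}$ be the locus of points of type $Z$. By multi-transversality and (\ref{inj}), the map $\mathbf{Z}\to\mathbf{Y}$ is a proper immersion with normal crossings and normal bundle $\nu$. It is locally injective, so among the points of $\mathbf{Z}(\C)$ lying over $Y$ the real ones form an open and closed subset. Dividing by conjugation, we obtain a proper immersion with normal crossings
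\begin{equation}
\label{imm}
V_{\R}\sqcup V_{\C}\longrightarrow Y.
\end{equation}
Here $V_{\R}$ records real points of type $Z$ and has codimension $c$, while $V_{\C}$ records conjugate pairs and has codimension $2c$.

\subsection{Thom spectra and path-components}
\label{spectra}

Let $\cS$ be bounded, and let $O_{n}\subset J_{n}$ be the corresponding open set. Define
\[
K_{\cS}=\operatorname*{hocolim}_{n}\;O_{n}\times_{U(n)}V_{n}(\C^{\infty}),
\]
where $U(n)$ acts on the target of $f$ and the maps are given by $f\mapsto f\oplus\mathrm{id}$. Conjugation acts on $K_{\cS}$ and on the virtual bundle $\vartheta=\C^{n+1}-\gamma_{n}$, where $\gamma_n$ is the tautological bundle. Let $E_{\cS}$ be the genuine $C_{2}$-equivariant Thom spectrum of $-\vartheta$. It does not depend on $m$. For a general class put $E_{\cS}=\operatorname{hocolim}_{t}E_{\cS_{\leq t}}$.

We use isotropy separation and the tom Dieck splitting as in \cite{LMS}. The geometric fixed point spectrum $\Phi E_{\cS}$ is given by the same construction with real polynomials and $O(n)$. For smooth curves, $f\mapsto\ker df$ gives $K_{\sm}\simeq\C P^{\infty}$. Hence $(E_{\sm})_{hC_{2}}\simeq MTO(2)$ and $\Phi E_{\sm}\simeq MTO(1)$.

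Let $\cS=\cS'\cup Z$ and $G=U(e)\times U(e-1)$. Passing to the kernel and cokernel of $df$ identifies $K_{\cS}\setminus K_{\cS'}$ equivariantly with $Z_{hG}$. Its normal bundle minus $\vartheta$ is $\nu$. So $E_{\cS}/E_{\cS'}$ is the suspension spectrum of the Thom space $(Z_{hG})^{\nu}$. The tom Dieck splitting now gives a cofibre sequence
\begin{equation}
\label{cofI}
E_{\cS'}^{C_{2}}\longrightarrow E_{\cS}^{C_{2}}\stackrel{q}{\longrightarrow}\Sigma^{\infty}(L_{\R}\sqcup L_{\C})^{\nu},
\end{equation}
where
\[
L_{\R}=Z(\R)_{h(O(e)\times O(e-1))},\qquad L_{\C}=Z(\C)_{h(G\rtimes C_{2})}.
\]
The bundle $\nu$ has real rank $c$ on $L_{\R}$ and $2c$ on $L_{\C}$.

For the nodal stratum we combine the second component of $q$ with the map to geometric fixed points. The fibre of the latter is $(E_{\nod})_{hC_{2}}$, so we obtain a cofibre sequence
\begin{equation}
\label{cofF}
MTO(2)\longrightarrow E_{\nod}^{C_{2}}\stackrel{q}{\longrightarrow}\Phi E_{\nod}\times\Sigma^{\infty}L_{\C}^{\nu}.
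\end{equation}

\begin{lemma}
\label{pi0}
For every open class, $\pi_{0}\Phi E_{\cS}=0$ and $\pi_{0}E_{\cS}^{C_{2}}\cong\pi_{0}MTO(2)\cong\Z$.
\end{lemma}

\begin{proof}
Recall that $\pi_{0}MTO(1)=0$, and that Euler characteristic identifies $\pi_{0}MTO(2)$ with $\Z$ \cite{GMTW, Wahl}. Each stratum adds only cells of positive dimension. So $\pi_{0}\Phi E_{\cS}=0$, and $\pi_{0}MTO(2)\to\pi_{0}E_{\cS}^{C_{2}}$ is onto. The further map to $\pi_{0}\Sigma^{-2}MU=\Z$ sends a surface to the Todd genus of its orientation cover. This is its Euler characteristic, which proves injectivity.
\end{proof}

\subsection{Maps to infinite loop spaces}
\label{maps}

A \emph{regular family} is a proper flat holomorphic map $\pi:W\to B$ of complex manifolds, commuting with given antiholomorphic involutions, whose fibres are curves with germs in $\cS$. Choose jets of holomorphic exponential maps on $W$ and $B$, smoothly and equivariantly; the space of choices is contractible. The Taylor polynomials of $\pi$ then define an equivariant map $W\to K_{\cS}$ that pulls $\vartheta$ back to $TW-\pi^{*}TB$. The equivariant Pontryagin--Thom construction gives $B\to\Omega^{\infty}E_{\cS}$. Its restriction to the fixed set is the map
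\[
\alpha:B^{C_{2}}\longrightarrow\Omega^{\infty}E_{\cS}^{C_{2}}.
\]
We construct it over the complex base because the total space over $B^{C_{2}}$ need not be a manifold. It is natural in $\cS$ and under pullbacks that remain regular. For the universal curve it lands in the component $\Omega^{\infty}_{g}E_{\cS}^{C_{2}}$. We need three properties.

\begin{enumerate}
\item[(P1)] The composite $Y\to\Omega^{\infty}\Phi E_{\cS}$ is the Pontryagin--Thom map of the real locus $\mathbf{C}(\R)\to Y$. This is seen by restricting the collapse map to fixed points.

\item[(P2)] For $q$ as in (\ref{cofI}), $q\alpha$ is the Pontryagin--Thom map of the immersion (\ref{imm}). Away from the image of the immersion, the resulting lift to the fibre of $q$ is the map $\alpha$ for $\cS'$.

Indeed, by transversality $q\alpha$ is the restriction of the equivariant collapse map of $\mathbf{Z}\to\mathbf{Y}$. Over $Y$ this is a sum of two maps, supported near the real and the non-real points of $\mathbf{Z}$. The first comes from the fixed set of the Thom space and the second from a free $C_{2}$-manifold. They are therefore the two tom Dieck components.

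\item[(P3)] Suppose that two families are obtained from a common part by attaching product families of smooth surfaces, smoothly and equivariantly, along trivialized boundary circles. Then their maps $\alpha$ differ up to homotopy by a translation.

To see this, embed the common part on one side of an invariant hyperplane, and embed each product part on the other side independently of the base point. Each collapse map is then the concatenation of a common family of paths with one fixed path. The argument also applies to smooth equivariant surface bundles over a real base. If the common part has no fixed points, the common paths are constant in $\Omega^{\infty}\Phi E_{\cS}$.
\end{enumerate}

We next describe curves with prescribed singular points. Fix real equations $f_{1},\dots,f_{k}$ and complex equations $f_{k+1},\dots,f_{k+l}$ of singular germs. Parametrize the branches, compatibly with conjugation if $j\leq k$, so that
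\[
R_{j}=\C\{z\}/(f_{j})\subset\textstyle\prod_{i}\C\{t_{i}\}.
\]
Take $M$ so large that the ideal $\prod_{i}(t_{i}^{M})$ lies in a high power of the maximal ideal of $R_{j}$. Put
\[
g'=g-\sum_{j\leq k}\delta(f_{j})-2\sum_{j>k}\delta(f_{j}).
\]
Let $T$ be the space of curves in $\sR^{\cS'}_{g',a,b}$ with one further smooth point for each branch of these germs, and of the conjugate germs for $j>k$. Each further point carries an $M$-jet of a local coordinate, and all the data are compatible with $\sigma$. Forgetting higher jets gives
\begin{equation}
\label{Tequiv}
T\simeq\sR^{\cS'}_{g',a',b'},
\end{equation}
where $a'-a$ is the number of real branches. A curve in $T$ can be \emph{pinched} by replacing its local rings at the further points with the subrings $R_{j}$. This gives an integral real curve of genus $g$. Let $D$ be a small ball in the product of the versal bases of the $f_{j}$, taking real points for $j\leq k$.

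\begin{lemma}
\label{plumb}
Over any compact subset $T_{0}\subset T$, the pinched family extends to a family over $T_{0}\times D$, for $D$ small enough. Near the pinched points this family is pulled back from the versal deformation over $D$. Elsewhere it is smoothly and equivariantly independent of the point of $D$. If $v\in D$ is not in the discriminant, then the map $\alpha$ for $\cS'$ on $T_{0}\times\{v\}$ is homotopic to a translate of $\alpha|_{T_{0}}$.
\end{lemma}

\begin{proof}
Write $T=\mathbf{T}(\R)$. We may take $\mathbf{T}$ affine, by removing a hypersurface on which $\mathbf T$ has no real points. The jets then lift to regular functions $t_{i}$ near the marked sections, compatibly with $\sigma$. Over a small complex neighbourhood $U$ of $T_{0}$, these identify a neighbourhood of the sections with a product of $U$ and discs. So the pinched family contains the product of $U$ with a representative of each germ.

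Each $t_{i}$ is a quotient of functions of $z$. It therefore extends to the versal deformation near a boundary annulus and trivializes it there. We can thus glue in the product of $U$ with the versal deformations. The result is a proper flat family of integral curves with real structure. Over $U\times\{v\}$ it is regular, and it is obtained from the original family by replacing product discs with product Milnor fibres. Now apply (P3).
\end{proof}

\section{The homology of the moduli spaces}

For a real number $r$, we call a map a \emph{homology $r$-equivalence} if its relative homology vanishes in degrees at most $r$. Coefficients are integral unless we say otherwise.

\subsection{Some requisite stability and vanishing results}
\label{requisite}

Let $N_{h,n}$ be the non-orientable surface with $h\geq1$ crosscaps and $n\geq0$ boundary circles. The stable homology of its diffeomorphism group is identified in \cite{Wahl, GMTW}. The range below follows from the statements about the maps $\mu$ and $\gamma$ in \cite[\S1.4]{RW}.

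\begin{theorem}[\cite{Wahl, GMTW, RW}]
\label{wahl}
The Pontryagin--Thom map of the universal bundle over $B\mathrm{Diff}_{\partial}(N_{h,n})$, with its boundary capped by discs, is a homology $h/3$-equivalence to a component of $\Omega^{\infty}MTO(2)$.
\end{theorem}

A \emph{fold map} will be a proper smooth map $W\to B$ of relative dimension one whose singularities have the local form $(u,x,y)\mapsto(u,x^{2}\pm y^{2})$. The real locus of the universal nodal curve is an example. The next result rests on the h-principle of Eliashberg and Ando. The spectrum $\Phi E_{\nod}$ is the spectrum that Sadykov associates to folds of relative dimension one.

\begin{theorem}[\cite{Sadykov}, Main Theorem]
\label{sadykov}
For a closed manifold $B$ of dimension at least two, the Pontryagin--Thom construction is a bijection from the cobordism classes of fold maps to $B$ onto $[B,\Omega^{\infty}\Phi E_{\nod}]$.
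\end{theorem}

The following two propositions are the cancellation results mentioned in the introduction. They are proved in the Appendix. Let $Y$ be our model of $\sR^{\nod}_{g,a,b}$, with $g\geq2$. A curve is \emph{dividing} if the real locus of its normalization $\tilde{C}$ disconnects $\tilde{C}$. Equivalently, $\tilde{C}/\sigma$ is orientable. A curve is non-dividing exactly when some path of smooth non-real points joins a point to its conjugate. So the non-dividing curves form an open subset $Y^{\nd}\subset Y$.

\begin{proposition}
\label{dividing}
$H_{i}(Y,Y^{\nd})=0$ for $i<g$.
\end{proposition}

Call a component of $C(\R)$ \emph{floating} if it is a solitary point or a smooth circle without marked points.

\begin{proposition}
\label{floating}
Let $Y_{k,l}\subset Y^{\nd}$ be the submanifold of curves with exactly $k$ crossings and $l$ conjugate pairs of nodes. The inclusion of the open subset of curves without floating components is an isomorphism on homology, for every local coefficient system on $Y_{k,l}$.
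\end{proposition}

Finally we record a form of the Vietoris--Begle theorem.

\begin{lemma}
\label{submersion}
Let $p:U\to B$ be a submersion of manifolds, $P\to B$ a fibration, and $u:U\to P$ a map over $B$. If $u$ is a homology $r$-equivalence on each fibre, then it is one with coefficients in any local system pulled back from $B$.
\end{lemma}

\begin{proof}
The spectral sequence of a good cover reduces us to the case $B=\R^{d}$ and $P=B\times P_{0}$. Let $\omega_{p}$ be the relative dualizing complex. The map $U\to P_{0}$ gives a class in $H^{0}(U;C_{*}P_{0})$. By Verdier duality this is a morphism from $Rp_{!}\omega_{p}$ to the constant complex $C_{*}P_{0}$. On the stalk at $x$ it is $C_{*}(p^{-1}x)\to C_{*}P_{0}$, so its cone lies in cohomological degrees less than $-r$. The functor $R\Gamma_{c}(B,-)[d]$ does not raise cohomological degree, and it takes our morphism to $C_{*}U\to C_{*}P_{0}$.
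\end{proof}

\subsection{A comparison argument}
\label{comparison}

We treat the sequences (\ref{cofI}) and (\ref{cofF}) together. Let $\mathsf{F}$ denote the target of $q$ in either of them. A \emph{structure} on a manifold $B$ means the following in the two cases.
\begin{enumerate}
\item[(I)] A proper immersion $V\to B$ with normal crossings, and a bundle map from its normal bundle to the bundle $\nu$ over $L_{\R}\sqcup L_{\C}$.
\item[(F)] Such an immersion for the nodal $L_{\C}$ alone, and a fold map $W\to B$. The fold map has $a$ disjoint sections that avoid its singular set, each with a non-zero vertical vector field. The immersions of $V$ and of the singular set jointly have normal crossings.
\end{enumerate}
A structure has a Pontryagin--Thom map $B\to\Omega^{\infty}\mathsf{F}$, which ignores the sections. By (P1) and (P2), $Y$ carries a structure whose map is $q\alpha$.

\begin{lemma}
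\label{classify}
Let $B$ be a compact manifold with a structure on $\partial B$. Up to homotopy relative to $\partial B$, every extension of the Pontryagin--Thom map over $B$ comes from an extension of the structure.
\end{lemma}

\begin{proof}
Normal crossings can be achieved by a small perturbation, so we drop that condition. Structures on simplices, transverse to all faces, form a Kan complex that classifies structures up to cobordism, also relative to a boundary. We must show that its Pontryagin--Thom map to $\Omega^{\infty}\mathsf{F}$ is a weak equivalence. For immersions this is proved in \cite{KS}.

Let $\mathcal{X}_{a}$ be the complex of fold maps with $a$ sections. Disjoint union makes $\mathcal{X}_{0}$ an H-space. By Theorem \ref{sadykov}, the map $\mathcal{X}_{0}\to\Omega^{\infty}\Phi E_{\nod}$ is bijective on free homotopy classes of maps from $S^{n}$ for $n\geq2$. The same holds for maps from $S^{1}\times S^{1}$, and hence from its retracts $S^{1}$ and a point. Both sides are thus connected H-spaces, and the map is a weak equivalence.

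Forgetting a section gives $\mathcal{X}_{a}\to\mathcal{X}_{a-1}$. Adding a trivial marked circle is a homotopy inverse. For one composite, the new unmarked circle can be shrunk through a definite fold. For the other, the section has a trivialized interval as neighbourhood, and one indefinite fold splits a marked circle off this interval.
\end{proof}

A structure divides $B$ into submanifolds $B_{\lambda}$ according to the \emph{type} $\lambda$ of a point.

In case (I) the type is $(k,l)$, the numbers of sheets of $V$ through the point that lie over $L_{\R}$ and $L_{\C}$. We put
\[
L_{\lambda}=(L_{\R}^{k})_{h\Sigma_{k}}\times(L_{\C}^{l})_{h\Sigma_{l}},\qquad c_{\lambda}=c(k+2l).
\]

In case (F) the type is $(\gamma,l)$, where $\gamma$ is the fibre of $W$ with its floating components removed. Thus $\gamma$ is a closed $1$-manifold $\tilde{\gamma}$ with $a$ oriented marked points, in which $k$ pairs of other points are identified. Each circle contains at least one of these $2k+a$ points. The group of diffeomorphisms preserving these data has contractible components, and we write $\mathrm{Aut}\,\gamma$ for its finite group of components. We put
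\[
L_{\lambda}=B\mathrm{Aut}\,\gamma\times(L_{\C}^{l})_{h\Sigma_{l}},\qquad c_{\lambda}=k+2l.
\]

In both cases $B_{\lambda}$ has codimension $c_{\lambda}$, and the union of the $B_{\lambda}$ with $c_{\lambda}\leq d$ is open. There is a classifying map $B_{\lambda}\to L_{\lambda}$, and the normal bundle of $B_\lambda$ is pulled back from a bundle $\nu_{\lambda}$ on $L_\lambda$. A crossing contributes to $\nu_\lambda$ the tensor product of the tangent lines of its two branches.

Let $B_{\lambda}^{0}\subset B_{\lambda}$ be the open subset where there are no floating components. In case (I) this is all of $B_{\lambda}$. The germ of the structure along $B^{0}_{\lambda}$ is determined, up to contractible choice, by the classifying map, and every classifying map occurs. This follows from the tubular neighbourhood theorem, the Morse lemma with parameters at the crossings, and the contractibility of $\mathrm{Diff}_{\partial}[0,1]$ along the edges; compare \cite[\S5]{Kalmar}. In particular the Pontryagin--Thom map on $B^{0}_{\lambda}$ factors through a map $L_{\lambda}\to\Omega^{\infty}\mathsf{F}$.

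\begin{proposition}
\label{compare}
Let $P\to\Omega^{\infty}\mathsf{F}$ be a fibration, with pullbacks $P_{\lambda}\to L_{\lambda}$. Let $Y$ be a manifold with a structure, and let $\alpha:Y\to P$ lift its Pontryagin--Thom map. Suppose that for each $\lambda$, with coefficients in the orientation system of $\nu_{\lambda}$,
\begin{enumerate}
\item[(i)] $Y^{0}_{\lambda}\to Y_{\lambda}$ is a homology isomorphism, and
\item[(ii)] $Y^{0}_{\lambda}\to P_{\lambda}$ is a homology $(r-c_{\lambda})$-equivalence.
\end{enumerate}
Then $\alpha$ is a homology $r$-equivalence.
\end{proposition}

\begin{proof}
Consider closed stably framed $n$-manifolds with a structure and a lift of its Pontryagin--Thom map to $P$. Let $A^{d}_{n}$ be their bordism group when only types with $c_{\lambda}\leq d$ are allowed. By Lemma \ref{classify}, $\operatorname{colim}_{d}A^{d}_{n}=\pi^{s}_{n}(P_{+})$.

By excision, the relative term in the exact sequence of $A^{d-1}_{*}\to A^{d}_{*}$ is the bordism group of germs of such data along the submanifolds $B_{\lambda}$ with $c_{\lambda}=d$. We claim that forbidding floating components in the fibres over $B_\lambda$ does not change this group.

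Near $B_{\lambda}$ the fold map is a disjoint union of two parts. One contains $\gamma$. The other contains the floating components and has only definite folds. The space of components of the fibres of this second part is a manifold $X$ with boundary, immersed in $B$ with codimension zero. By the Morse lemma and the equivalence $\mathrm{Diff}(S^{1})\simeq O(2)$, the second part has the form
\[
\{(x,z):|z|^{2}=h(x)\}.
\]
Here $z$ lies in a Euclidean plane bundle over $X$, and $h\geq0$ is a defining function for $\partial X$. Replacing $h$ by $h-s$, for $s$ increasing past the maximum of $h$, gives a cobordism through definite folds to the empty family. We perturb it to have normal crossings, and the lift to $P$ extends along it. This proves surjectivity. The same construction applied to a bordism, relative to its boundary, proves injectivity.

By the claim and the description of germs above, the relative term is
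\[
\bigoplus_{c_{\lambda}=d}\pi^{s}_{n}(P_{\lambda}^{\nu_{\lambda}}).
\]
Filter $Y$ by codimension in the same way. Pulling back the structure along transverse maps takes the framed bordism sequences of this filtration to the sequences above. By (i), the relative terms for $Y$ are the sums of the groups $\pi^{s}_{n}((Y^{0}_{\lambda})^{\nu_{\lambda}})$. By (ii) and the Thom isomorphism, the maps of relative terms are onto for $n\leq r$ and bijective for $n\leq r-1$. The five lemma gives the same conclusion for $\pi^{s}_{n}(Y_{+})\to\pi^{s}_{n}(P_{+})$. The Hurewicz theorem completes the proof.
\end{proof}

\subsection{Nodal curves}
\label{nodal}

Theorem \ref{first} is the case $a=b=0$ of the following.

\begin{theorem}
\label{nodalthm}
For all $g,a,b\geq0$, the map $\alpha:\sR^{\nod}_{g,a,b}\to\Omega^{\infty}_{g}E_{\nod}^{C_{2}}$ is a homology $(g-a)/3$-equivalence.
\end{theorem}

\begin{proof}
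Put $r=(g-a)/3$. The source is non-empty and the target is connected, so we may assume $g\geq3$. By Proposition \ref{dividing} we may replace $Y$ by $Y^{\nd}$. We apply Proposition \ref{compare} in case (F), with $P=\Omega^{\infty}_{g}E_{\nod}^{C_{2}}$. By Lemma \ref{pi0}, each fibre of $P$ is equivalent to a single component of $\Omega^{\infty}MTO(2)$. Hypothesis (i) is Proposition \ref{floating}.

For (ii), let $\lambda=(\gamma,l)$ have $k$ crossings. We may assume $c_{\lambda}\leq r$, and it suffices to compare homotopy fibres over $L_{\lambda}$. The symmetry group of a complex node is equivalent to $U(1)\wr\Sigma_{2}$. So the homotopy fibre $T'$ of $Y^{0}_{\lambda}\to L_{\lambda}$ is the moduli space of smooth non-dividing curves $\tilde{C}$ of genus $g-k-2l$, with $\tilde{C}(\R)$ identified with $\tilde{\gamma}$ and with $2l+b$ framed conjugate pairs of points.

Let $w\leq2k+a$ be the number of circles in $\tilde{\gamma}$. Then $\tilde{C}/\sigma$ is the surface $N_{h,w}$, where
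\begin{equation}
\label{genus}
h=g-k-2l+1-w\;\geq\;g+1-a-3k-2l\;>\;3(r-c_{\lambda})\;\geq\;0.
\end{equation}
Every diffeomorphism of the boundary of a connected non-orientable surface extends over the surface, and the space of conformal structures is contractible. Hence
\[
T'\simeq B\mathrm{Diff}_{\partial}(N_{h,w+2l+b}).
\]

Up to homotopy, $T'$ is a component of the space $T$ of section \ref{maps}, with $\cS'=\sm$ and all $f_{j}$ nodes. Let $T_{0}\subset T'$ be compact, and form the family over $T_{0}\times D$ given by Lemma \ref{plumb}. Its structure of type (F) is pulled back from $D$. Transport in the fibration $P|_{D}$ therefore identifies the map from $T_{0}$ to the fibre over $0$ with the map from $T_{0}\times\{v\}$ to the fibre over $v$.

Take $v$ outside the discriminant. Over $T_{0}\times\{v\}$ we have a smooth equivariant surface bundle, trivialized near its real locus and on the annuli that replace the conjugate nodes. Replace these product pieces by pairs of discs interchanged by $\sigma$. By (P3) this changes the map to the fibre of $q$ only by a translation. The action is now free, so the map is the Pontryagin--Thom map of the quotient bundle, with values in $\Omega^{\infty}(E_{\sm})_{hC_{2}}=\Omega^{\infty}MTO(2)$. This is the map of Theorem \ref{wahl}.

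Since $T_{0}$ was arbitrary, the two maps agree on the homology of $T'$. By Theorem \ref{wahl} and (\ref{genus}), hypothesis (ii) holds.
\end{proof}

\subsection{Adding a stratum}
\label{adding}

\begin{theorem}
\label{step}
Let $\cS=\cS'\cup Z$, where $\cS$ and $\cS'$ are bounded open classes and $Z$ is a stratum with invariants $c$ and $\delta$. Let $\ell\geq3$ satisfy $2\delta+1\leq\ell c$. Suppose that $\alpha$ is a homology $(g-a)/\ell$-equivalence on $\sR^{\cS'}_{g,a,b}$ for all $g,a,b$. Then the same holds for $\cS$.
\end{theorem}

\begin{proof}
Put $r=(g-a)/\ell$. We apply Proposition \ref{compare} in case (I), with $P=\Omega^{\infty}_{g}E_{\cS}^{C_{2}}$. The fibre of $P$ is $\Omega^{\infty}_{g}E_{\cS'}^{C_{2}}$. Only hypothesis (ii) needs proof. Fix $\lambda=(k,l)$ with $c_{\lambda}\leq r$.

Write $\cK=\cK_{e-1}$, and put
\[
\tilde{L}=Z(\R)^{k}\times Z(\C)^{l},\qquad
\mathcal{G}=(\cK(\R)\wr\Sigma_{k})\times((\cK(\C)\rtimes C_{2})\wr\Sigma_{l}).
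\]
Then $L_{\lambda}\simeq\tilde{L}_{h\mathcal{G}}$. The classifying map of $Y_{\lambda}$ is given by a principal $\mathcal{G}$-bundle $\tilde{Y}\to Y_{\lambda}$ and an equivariant map $\tilde{Y}\to\tilde{L}$. This map records the jets of the equations at the points of type $Z$. It is a submersion: the group action supplies the directions along the contact orbits, and multi-transversality supplies the others.

By Lemma \ref{submersion} and the Serre spectral sequence over $B\mathcal{G}$, it is enough to consider one point $x=(f_{1},\dots,f_{k+l})$ of $\tilde{L}$. We must show that the map from the fibre $\tilde{Y}_{x}$ to the fibre of $P_{\lambda}$ is a homology $(r-c_{\lambda})$-equivalence.

We first show that pinching identifies $\tilde{Y}_{x}$ up to homotopy with the space $T$ of section \ref{maps}. Let $Y_{x}$ be the space of curves in $Y_{\lambda}$ whose points of type $Z$ are labelled and are isomorphic to the germs $f_{j}$, over $\R$ when $j\leq k$. Then $\tilde{Y}_{x}\to Y_{x}$ is a principal bundle for the product of the stabilizers of the $f_{j}$ in $\cK$.

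By finite determinacy, the family of germs over $Y_{x}$ is locally trivial, so it can be normalized at the labelled points. Hence pinching makes $T\to Y_{x}$ a principal bundle too. Its group is the product of the images of the groups $\mathrm{Aut}\,R_{j}$ acting on $M$-jets of the coordinates $t_{i}$.

For each $j$, both groups map with unipotent kernel to $GL_{e}\times GL_{e-1}$. By finite determinacy they have the same image, namely the linear parts of the contact symmetries of $f_{j}$. Dividing either bundle by its unipotent kernel gives the same space: the bundle of those frames of $\ker d\pi$ and $\operatorname{coker}d\pi$ that come from isomorphisms with the $R_{j}$. Torsors under unipotent groups have contractible sets of real and of complex points. So $\tilde{Y}_{x}\simeq T$, and the two resulting trivializations of $\nu_{\lambda}$ agree up to homotopy.

Next we identify the map to the fibre. Choose a real line through $0\in D$ that is not contained in the discriminant and whose direction has non-zero image $v_{j}$ in each $\nu_{f_{j}}$. A general line will do. Transport along the normal ray spanned by $(v_{1},\dots,v_{k+l})$ identifies the fibre of $P_{\lambda}$ with $\Omega^{\infty}_{g}E_{\cS'}^{C_{2}}$. By (P2), our map then becomes the following composite: push $T$ off $Y_{\lambda}$ in this constant normal direction, and apply $\alpha$ for $\cS'$.

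On a compact subset $T_{0}$, the family of Lemma \ref{plumb} over the chosen line has this same normal velocity. For small parameters it is therefore homotopic to the push-off, in the complement of the immersion (\ref{imm}). By that lemma, our map agrees on homology with a translate of
\[
\alpha:T\simeq\sR^{\cS'}_{g',a',b'}\longrightarrow\Omega^{\infty}_{g'}E_{\cS'}^{C_{2}}.
\]
Each germ has at most $\delta+1$ branches, so
\[
g'-a'\;\geq\;g-a-k(2\delta+1)-2l\delta\;\geq\;g-a-\ell c_{\lambda}\;=\;\ell(r-c_{\lambda})\;\geq\;0.
\]
The hypothesis on $\cS'$ now gives the result.
\end{proof}

\subsection{Proof of the main theorem}
\label{pfmain}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\cS$ is bounded. By Lemma \ref{filter} it is obtained from $\nod$ by adding finitely many strata. Choose $\ell\geq3$ with $2\delta+1\leq\ell c$ for each of them. By Theorems \ref{nodalthm} and \ref{step}, $\alpha$ is a homology $g/\ell$-equivalence on $\sR^{\cS}_{g}$.

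Suppose also that the germs are planar. A sheet of $\mathbf{Z}\to\mathbf{Y}$ has codimension $c$. It maps into the $\delta$-constant locus under the submersion from $\mathbf Y$ to the versal base of the germ. That locus has codimension $\delta$ \cite{DH}. So $c\geq\delta\geq1$, and we may take $\ell=3$. For an unbounded class and fixed $g$ we have $\sR^{\cS}_{g}=\sR^{\cS_{\leq t}}_{g}$ for large $t$, because the stack has finite type. Taking the colimit over $t$ proves (ii).

For (i), we claim that the codimension of $\{\tau>t\}$ in $J_{n}$ tends to infinity with $t$, uniformly in $n$. For fixed $n$ this is Tougeron's theorem that finite contact determinacy holds in general \cite{Wall}. Uniformity follows by eliminating variables, since the locus of embedding dimension at least $e$ has codimension $e(e-1)$.

Given $i$, choose $t\geq1$ so that every stratum on which $\tau>t$ has $c\geq i+2$. By Lemma \ref{filter}, (\ref{imm}) and (\ref{cofI}), replacing $\cS$ by $\cS_{\leq t}$ changes the source and the target of $\alpha$ by $(i+1)$-connected maps. So (i) follows from the bounded case.

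For the class of all germs, the same estimate shows that the complement of $O_{n}$ in the vector space $J_{n}$ has arbitrarily large codimension as $t$ grows. This holds on both complex and real points. So $K_{\cS}$ is equivariantly equivalent to $BU$. The Thom spectrum of $\gamma_{n}-\C^{n+1}$ is $\Sigma^{-\rho}MU_{\R}$, which proves (iii).
\end{proof}

\subsection{Calculations}
\label{calculations}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Rationally $E^{C_{2}}\simeq E_{hC_{2}}\vee\Phi E$. The cohomology of a component of $\Omega^{\infty}E^{C_{2}}$ is free graded-commutative on the positive degree cohomology of this spectrum. In each of the three cases $H^{*}(E;\Q)$ is even, and conjugation acts by $(-1)^{j}$ in degree $2j$. So $E_{hC_{2}}$ contributes the groups $H^{4i}(E;\Q)$. The smooth part contributes one class in each degree $4i$, and $MTO(1)$ is rationally trivial.

The nodal stratum adds $\Q[c_{1},c_{2}]$ shifted up by two, which has dimension $i$ in degree $4i$. For its real points, the symmetry group of a crossing is finite and reverses $\nu$, so crossings contribute nothing. The symmetry group of a solitary point is $O(2)$, acting trivially on $\nu$. This gives one class in each degree $4i+1$.

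For all planar germs, the codimension estimate above identifies $K_{\cS}$ with the locus where $df$ has corank at most one. The part of corank one is $BU(2)\times BU(1)$, with normal bundle $\mathrm{Hom}(A,B)$, where $A$ and $B$ are the tautological bundles. It adds $\Q[c_{1}(A),c_{2}(A),c_{1}(B)]$ shifted up by two, which has dimension $i(i+1)$ in degree $4i$. Over $BO(2)\times BO(1)$, the virtual bundle $\mathrm{Hom}(A,B)-A+B$ has first Stiefel--Whitney class $w_{1}(B)$. So its Thom spectrum is rationally trivial.

For all germs, $\Phi MU_{\R}=MO$ is torsion, and $\pi_{4i+2}MU$ has rank $p(2i+1)$.

(b) Hill and Hopkins \cite{HH} prove that $H\underline{\Z}\wedge(\Omega^{\infty}\Sigma^{n\rho}MU_{\R})_{+}$ is a wedge of modules $H\underline{\Z}\wedge S^{j\rho}$, for every integer $n$; see also \cite{KW}. There are no non-zero module maps between these summands for different $j$, so the same holds for each component. Now compare underlying spectra with geometric fixed points. The $j$th mod $2$ Betti number of the fixed set equals the $2j$th Betti number of the underlying component. The rational cohomology of that component is polynomial on $p(j+1)$ generators in each degree $2j>0$.

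(c) The universal stable curve is a regular family. So $\alpha$ factors through $\overline{\mathcal{M}}_{g}(\R)$, and Theorem \ref{first} applies.
\end{proof}

In particular the space of irreducible nodal real curves has first Betti number one for $g\geq6$. The generator counts, along a loop, the windows born at solitary points minus the windows that die at them.

\section{Appendix: Vanishing proofs}

Here we prove Propositions \ref{dividing} and \ref{floating}. Let $S$ be a compact connected surface with finitely many marked points, in the interior or on the boundary. Arcs in $S$ have their ends on $\partial S$ and avoid the marked points. Their ends may slide during isotopies. Let $\mathcal{N}(S)$ be the simplicial complex of isotopy classes of systems of disjoint arcs with connected complement. The next lemma is a variant of a result of Harer \cite{Harer}. We include a proof because of the marked points.

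\begin{lemma}
\label{arcs}
If $S$ is orientable and $\partial S\neq\emptyset$, then $\tilde{H}_{i-1}(\mathcal{N}(S))=0$ for $i<b_{1}(S)$.
\end{lemma}

\begin{proof}
Grade augmented chain complexes by the number of arcs, so the claim is that $C_{*}\mathcal{N}(S)$ has no homology below degree $b_{1}(S)$. We may assume $b_{1}(S)\geq1$.

Let $\mathcal{A}(S)$ be the complex of all systems of disjoint, non-isotopic essential arcs. Here an arc is inessential if it cuts off a disc with no interior marked point and at most one boundary marked point. Collapse each unmarked boundary circle, and a subinterval of each interval between marked points, to a vertex. This identifies $\mathcal{A}(S)$ with the arc complex of \cite{Hatcher}. It is contractible, since $S$ is not a disc.

For a system $A$, let $\beta(A)$ consist of the arcs whose two sides lie in different components of $S\setminus A$. Removing any other arc leaves $\beta(A)$ unchanged, while removing an arc of $\beta(A)$ makes it smaller. So we may filter $C_{*}\mathcal{A}(S)$ by $|\beta(A)|$. The bottom term is $C_{*}\mathcal{N}(S)$. The other graded pieces are sums of complexes
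\[
C_{*}\mathcal{N}(S_{1})\otimes\dots\otimes C_{*}\mathcal{N}(S_{v})
\]
shifted up by $|\beta|$. Here $S_{1},\dots,S_{v}$, with $v\geq2$, are the pieces obtained by cutting along $\beta$ and collapsing each cut to a marked point.

By induction on the dimension of the arc complex, such a complex has no homology below degree
\[
|\beta|+\sum_{j}b_{1}(S_{j})=b_{1}(S)+v-1\geq b_{1}(S)+1.
\]
The same is then true of $C_{*}\mathcal{A}(S)/C_{*}\mathcal{N}(S)$. Since $C_{*}\mathcal{A}(S)$ is acyclic, the lemma follows.
\end{proof}

Suppose now that the double of $S$, punctured at the marked points, is hyperbolic. Shrinking an arc of $S$ to length zero produces a crossing, and shrinking an unmarked boundary circle produces a solitary point. Let $\mathcal{X}$ be a simplicial complex of disjoint systems of such arcs or circles. Let $\mathcal{T}_{\mathcal{X}}$ be the Teichm\"uller space of $S$, enlarged by allowing the systems in $\mathcal{X}$ to have length zero.

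In symmetric Fenchel--Nielsen coordinates on the double, there is no twist parameter along these curves. So $\mathcal{T}_{\mathcal{X}}$ is a manifold with corners, with one open face for each simplex of $\mathcal{X}$; see \cite{Liu, Costello, Braun}. The interior and the open faces are Teichm\"uller spaces, and hence contractible. The nerve theorem gives $\partial\mathcal{T}_{\mathcal{X}}\simeq\mathcal{X}$. The Serre spectral sequence then gives the following.

\begin{lemma}
\label{corners}
Let $Q$ be a fibre bundle over the orbifold quotient of $\mathcal{T}_{\mathcal{X}}$ by a discrete group of mapping classes. If $\tilde{H}_{i-1}(\mathcal{X})=0$ for $i<d$, then $H_{i}(Q,\partial Q)=0$ for $i<d$, with any local coefficients. \qed
\end{lemma}

In the applications the fibre bundle records the tangent vectors at the marked points and the frames used to define $Y$.

\begin{proof}[Proof of Proposition \ref{dividing}]
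Let $Y^{\mathrm{div}}=Y\setminus Y^{\nd}$. Consider the submanifold of $Y$ consisting of curves with exactly $s$ solitary points and $l$ conjugate pairs of nodes. It has codimension $s+2l$. Let $Q_{s,l}$ be its intersection with $Y^{\mathrm{div}}$.

Take a curve in $Q_{s,l}$, and choose one of the two halves of its normalization. At each crossing choose real coordinates $x,y$ on the branches, with positive imaginary part on this half. The smoothing $xy=t$ joins each half to itself if $t<0$, and joins the two halves to each other if $t>0$. So within the submanifold, $Q_{s,l}$ is locally the orthant on which all these parameters satisfy $t\leq0$.

It follows that each component of $Q_{s,l}$ has the form considered in Lemma \ref{corners}. The surface $S$ is the quotient of the normalization of a curve without crossings. It is orientable, it has non-empty boundary, and $b_{1}(S)=g-s-2l$. Shrinking a system of arcs keeps the curve irreducible exactly when the system has connected complement, so $\mathcal{X}=\mathcal{N}(S)$. By Lemmas \ref{arcs} and \ref{corners},
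\[
H_{j}(Q_{s,l},\partial Q_{s,l})=0\qquad\text{for }j<g-s-2l,
\]
with any local coefficients.

Let $n=\dim Y$, and take coefficients in the orientation system of $Y$. By Lefschetz duality, $H^{n-i}_{c}(Q_{s,l})=0$ for $i<g$. The sets $Q_{s,l}$ stratify $Y^{\mathrm{div}}$, so $H^{n-i}_{c}(Y^{\mathrm{div}})=0$ for $i<g$. By Alexander duality this group is $H_{i}(Y,Y^{\nd})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{floating}]
On $Y_{k,l}$ all crossings persist, so the number of floating components changes only at solitary points. The curve $x^{2}+y^{2}=t$ contributes one floating component for $t\geq0$ and none for $t<0$. Hence the set $U_{j}\subset Y_{k,l}$ of curves with at most $j$ floating components is open. The set $Q_{j}=U_{j}\setminus U_{j-1}$ is locally an orthant in $U_{j}$. By excision, $H_{*}(U_{j},U_{j-1})\cong H_{*}(Q_{j},\partial Q_{j})$.

Each component of $Q_{j}$ has the form considered in Lemma \ref{corners}, where $S$ is now non-orientable and has $j$ unmarked boundary circles. The orientation cover of the interior of $S$ is connected. So any set of these circles, including all of them, can be shrunk while the curve remains irreducible and non-dividing. Thus $\mathcal{X}$ is the full simplex on $j$ vertices, which is contractible for $j\geq1$.

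It follows that $H_{*}(U_{j},U_{j-1})=0$ for $j\geq1$, with any local coefficients. So $U_{0}\to Y_{k,l}$ is a homology isomorphism.
\end{proof}

\end{document}
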